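# Exact Out-Degree Condition for Disjoint Cycles: The Bermond–Thomassen Conjecture for Large $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1981, Bermond and Thomassen conjectured that every digraph with minimum out-degree at least $2k-1$ contains $k$ vertex-disjoint directed cycles. Alon showed that out-degree $64k$ suffices, Bucić reduced this to $18k$, and Bang-Jensen, Wang, and Wang recently obtained $2k+o(k)$. We prove the conjecture in its exact form for all sufficiently large $k$, with no assumption on the order or the structure of the digraph. The bound $2k-1$ is best possible even for oriented graphs.

**Keywords:** Digraphs; Out-degree; Disjoint cycles; Bermond–Thomassen conjecture

## 1 Introduction

Which degree conditions force many disjoint cycles is a basic question in graph theory. For graphs it was answered by Corrádi and Hajnal [9]: every graph with at least $3k$ vertices and minimum degree at least $2k$ contains $k$ disjoint cycles. For digraphs, and for **oriented graphs** (digraphs with no 2-cycle), the dense case is the best understood. Keevash, Kühn, and Osthus [10] found the semi-degree threshold for a Hamilton cycle in a large oriented graph. Zhou and Yan [17] showed that semi-degree $3n/8+O_H(1)$ forces a subdivision of a fixed multi-digraph $H$ in a large oriented graph of order $n$, with prescribed branch vertices and prescribed path lengths of at least 4.

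When $H$ consists of $k$ disjoint loops, an $H$-subdivision is a collection of $k$ disjoint cycles. If neither vertices nor lengths are prescribed, the required degree no longer depends on $n$, and a bound on the **minimum out-degree** $\delta^+(D)$ is enough. Let $f(k)$ be the least integer such that every digraph $D$ with $\delta^+(D)\ge f(k)$ contains $k$ disjoint cycles. The complete digraph of order $2k-1$ shows that $f(k)\ge 2k-1$, and Bermond and Thomassen conjectured that equality holds.

**Conjecture 1.1** [6]. *For every positive integer $k$, every digraph $D$ with $\delta^+(D)\ge 2k-1$ contains $k$ disjoint cycles.*

Thomassen [16] proved that $f(k)$ is finite and settled the case $k=2$. Lichiardopol, Pór, and Sereni [12] settled $k=3$. The conjecture also holds for tournaments [4] and for bipartite tournaments [2]. For general digraphs, Alon [1] proved $f(k)\le 64k$, and Bucić [8] proved $f(k)\le 18k$. Recently, Bessy, Muis, Sereni, Steiner, and Wiederrecht [7] proved a relaxation in which each cycle may contain one reversed arc. Using fractional cycle packings, Bang-Jensen, Wang, and Wang [5] obtained the asymptotic bound $f(k)=2k+o(k)$.

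We determine $f(k)$ exactly for all large $k$.

**Theorem 1.1.** *There is an integer $k_0$ such that for every $k\ge k_0$, every digraph $D$ with $\delta^+(D)\ge 2k-1$ contains $k$ disjoint cycles.*

The proof has three phases. First, a stability inequality for weighted cycles (Lemma 3.1) and a random greedy process locate, in a minimal counterexample, a set $X$ of about $2k$ vertices which behaves like a subdivided complete digraph. Second, we set aside paths that allow the vertices of $X$ to be paired into cycles without loss (Definition 4.1), and we repeat the first phase on the rest of the digraph. Each repetition halves the error, until it is $O(k^{0.01})$. Third, we find the remaining cycles by a contraction argument which preserves out-degrees exactly. The last cycle needs a separate counting argument.

Since $f$ is non-decreasing, the conjecture holds up to an additive constant for every $k$.

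**Corollary 1.1.** *There is an absolute constant $C$ such that $f(k)\le 2k+C$ for all $k$.*

Together with Proposition 2.1, Theorem 1.1 also determines the threshold for oriented graphs.

**Corollary 1.2.** *For all large $k$, the least minimum out-degree that forces $k$ disjoint cycles in an oriented graph is $2k-1$.*

Our constant $k_0$ is very large, and Conjecture 1.1 remains open for $4\le k<k_0$.

Section 2 contains the notation and the extremal example, and Section 3 collects the tools. Theorem 1.1 is proved in Section 4, where Subsection 4.2 treats the extremal case and Subsection 4.3 the non-extremal case.

## 2 Notation and Extremal Examples

### 2.1 Notation

Digraphs are finite and non-empty. They have no loops or parallel arcs, but may have 2-cycles. Paths and cycles are directed, a path may consist of one vertex, and "disjoint" means vertex-disjoint. A path runs from its **initial** vertex to its **terminal** vertex. We often identify a path or cycle with its vertex set.

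We write $N^+(v)$ and $N^-(v)$ for the out- and in-neighbourhood of $v$, and put $N^-[v]=N^-(v)\cup\{v\}$. For a vertex set $X$, let
$$d^+_X(v)=|N^+(v)\cap X|,\qquad M_X(v)=X\setminus N^+(v).$$
We say that $v$ **misses** the vertices of $M_X(v)$. In particular, every vertex misses itself. For a weight function $w$, put $w(S)=\sum_{v\in S}w(v)$.

The random set $Y(p)$ contains each element of $Y$ independently with probability $p$. Asymptotic notation refers to $k\to\infty$, and **whp** means with probability $1-o(1)$. We write $a=b\pm c$ for $|a-b|\le c$.

### 2.2 Extremal examples

The following construction is known (see [2, 3]). It shows that an extremal digraph need not contain any 2-cycle.

**Proposition 2.1.** *For every $k\ge2$, there is an oriented graph $D$ with $\delta^+(D)=2k-2$ and without $k$ disjoint cycles.*

**Proof.** Take vertices $x_1,\dots,x_{2k-1}$ and disjoint sets $Y_1,\dots,Y_{2k-1}$, each consisting of $2k-2$ new vertices. Add all arcs from $x_i$ to $Y_i$, and all arcs from $Y_i$ to $x_j$ for $j\ne i$. Every vertex has out-degree $2k-2$, and every cycle contains at least two of the vertices $x_i$. $\square$

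## 3 Preliminaries

### 3.1 Weighted cycles

For $t\ge0$, let $\|t\|=\min\{t,|t-1|\}$. Without the term $\|w(v)\|$, the next lemma is the dual form of the statement that $G$ has a fractional cycle packing of size $\delta^+(G)/2$. That statement also follows from [5] by taking blow-ups. The additional term shows that the inequality is nearly tight only if the weights are close to $0$ or $1$. Growing balls in a weighted metric, as we do here and in Lemma 4.3, is a standard technique (see [11]).

**Lemma 3.1** (Stability lemma). *Let $G$ be a digraph, and let $w:V(G)\to[0,\infty)$ satisfy $w(C)\ge2$ for every cycle $C$. Then*
$$\delta^+(G)\le\sum_{v\in V(G)}\Big(w(v)-\frac{\|w(v)\|}{40}\Big).$$

**Proof.** Write $w_v=w(v)$ and $u_v=1-w_v$. Put $\theta(v)=w_v-w_vu_v/20$ if $w_v<1$, and $\theta(v)=1$ otherwise. Since $0\le\theta(v)\le w_v-\|w_v\|/40$, it suffices to prove $\delta^+(G)\le\theta(V(G))$.

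Let $G$ be a counterexample of minimum order, with vertex set $V$. Then $\delta^+(G)\ge1$, so $G$ has a cycle and $w$ is not identically zero. If $w_v\ge1$ for some $v$, then $\delta^+(G)-1\le\delta^+(G-v)\le\theta(V)-1$, a contradiction. Hence $0<u_v\le1$ for all $v$.

For $a,b\in V$, let $\rho(a,b)$ be the least total weight of the interior vertices of a walk of positive length from $a$ to $b$, or $\infty$ if there is no such walk. Every closed walk contains a cycle, so
$$\rho(a,b)+\rho(b,a)\ge u_a+u_b\qquad\text{and}\qquad\rho(a,a)+w_a\ge2.\tag{1}$$

Fix $a\in V$ and $0\le r<2$, and put
$$I=\{b:\rho(a,b)+w_b\le r\},\qquad B=\{b:\rho(a,b)\le r<\rho(a,b)+w_b\}.$$
Then $a\notin I$, and all out-neighbours of vertices in $I\cup\{a\}$ lie in $I\cup B$. It follows that $\delta^+(G)\le|B|+\theta(I)$. Indeed, if $I=\emptyset$ we consider the vertex $a$, and otherwise we apply minimality to $G[I]$. Thus $\theta(V\setminus I)<|B|$, which gives
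$$0<\sum_{b\in B}u_b-\sum_{b:\,\rho(a,b)>r}w_b+\frac1{20}\sum_{b\in V}w_bu_b.\tag{2}$$

Let $\kappa\in\{1,5/4\}$. The set of $r\in[0,\kappa u_a]$ for which $b\in B$ has length $\lambda_\kappa(a,b)w_b$ with $\lambda_\kappa(a,b)\in[0,1]$; we take $\lambda_\kappa(a,b)=0$ if $w_b=0$. Integrate (2) over $r\in[0,\kappa u_a]$, multiply by $w_a$, and sum over $a$ and both values of $\kappa$. After symmetrizing in $a$ and $b$, we obtain
$$0<\sum_{a,b\in V}w_aw_b\Big(\frac{9}{80}u_au_b-\frac{\sigma_1+\sigma_{5/4}}2\Big),\tag{3}$$
where, with $\rho=\rho(a,b)$ and $\rho'=\rho(b,a)$,
$$\sigma_\kappa=\min\{\rho,\kappa u_a\}+\min\{\rho',\kappa u_b\}-u_b\lambda_\kappa(a,b)-u_a\lambda_\kappa(b,a).$$
We show that $\sigma_1+\sigma_{5/4}\ge u_au_b/4$ for all $a,b$, which contradicts (3).

If $\rho'\ge\kappa u_b$, then $\lambda_\kappa(b,a)=0$, and so
$$\sigma_\kappa\ge\min\{\rho,\kappa u_a\}+(\kappa-1)u_b.\tag{4}$$
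The symmetric bound holds if $\rho\ge\kappa u_a$. If neither condition holds, then $\sigma_\kappa\ge0$ by (1). Hence $\sigma_\kappa\ge0$ in all cases.

By (1) and symmetry, we may assume $\rho'\ge u_b$. If $\rho\ge u_a/2$, then (4) gives $\sigma_1\ge u_a/2$. If $\rho'\ge5u_b/4$, then (4) gives $\sigma_{5/4}\ge u_b/4$. In the remaining case, (1) yields $u_b+u_a/2<\rho'<5u_b/4$. Then $w_a>1/2$, and so $\lambda_{5/4}(b,a)\le u_b/(4w_a)<1/2$. Therefore
$$\sigma_{5/4}\ge\rho+\rho'-u_b-u_a/2\ge u_a/2.$$
Each of these three bounds is at least $u_au_b/4$. $\square$

### 3.2 Contraction and linking tools

An arc $uv$ is **contractible** if $vu$ is not an arc and $u,v$ have no common in-neighbour. To **contract** it, replace each arc $zu$ by $zv$ and delete $u$. This creates no loop or parallel arc, and every remaining vertex keeps its out-degree. Moreover, disjoint cycles in the new digraph lift to disjoint cycles in the old one. This operation and the next two lemmas go back to the arguments of Thomassen [16] and Alon [1].

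**Lemma 3.2.** *If $v$ has an in-neighbour and no arc entering $v$ is contractible, then $N^-[v]$ induces a digraph with positive minimum in-degree. In particular, $N^-[v]$ contains a cycle.*

**Proof.** Every $u\in N^-(v)$ receives an arc either from $v$ or from a common in-neighbour of $u$ and $v$. $\square$

**Lemma 3.3.** *In a digraph of order $n$ with maximum out-degree at most $d$, every vertex set $S$ contains at least $|S|^2/(n(d+1)^2)$ vertices $v$ whose sets $N^-[v]$ are pairwise disjoint.*

**Proof.** Each vertex lies in at most $d+1$ of the sets $N^-[v]$, $v\in S$. So their intersection graph has $e\le n\binom{d+1}2$ edges. By Turán's theorem, it has an independent set of size at least $|S|^2/(2e+|S|)$. $\square$

We also use Menger's theorem and the following known results.

**Lemma 3.4** [1]. *Every digraph with minimum out-degree at least $64m$ contains $m$ disjoint cycles.*

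**Lemma 3.5** (see [13]). *Let $\mathcal P$ and $\mathcal Q$ each be a family of disjoint paths in a digraph, with $|\mathcal P|\le|\mathcal Q|$. Then there are $|\mathcal Q|$ disjoint paths whose initial vertices include those of $\mathcal P$ and are among those of $\mathcal P\cup\mathcal Q$, and whose terminal vertices include those of $\mathcal P$ and are among those of $\mathcal P\cup\mathcal Q$.*

This is the augmenting-path form of Menger's theorem: augmenting the flow given by $\mathcal P$ never frees a source or a sink.

**Lemma 3.6** [14]. *A graph of order $N\ge3$ with degrees $d_1\le\dots\le d_N$ is Hamiltonian if $d_i>i$ for all $i<N/2$.*

Finally, we use two concentration inequalities.

- **Chernoff's bound.** If $Z$ is a sum of independent variables with values in $[0,2]$ and $\mathbb EZ\le\mu$, then $\mathbb P(|Z-\mathbb EZ|\ge t\mu)\le2e^{-t^2\mu/6}$ for $0<t\le1$.
- **Azuma's inequality.** If $Z_0,\dots,Z_\ell$ is a submartingale with $|Z_{i+1}-Z_i|\le c$, then $\mathbb P(Z_\ell\le Z_0-t)\le e^{-t^2/(2\ell c^2)}$ for $t>0$.

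## 4 Proof of Theorem 1.1

### 4.1 Preliminaries

Let $k$ be sufficiently large and put $d=2k-1$. Suppose that some digraph with minimum out-degree at least $d$ does not contain $k$ disjoint cycles. Throughout this section, $D$ is such a digraph with the least total number of vertices and arcs, and $V=V(D)$. Note that $k$ stays fixed, so we assume nothing about smaller values of $k$.

By minimality, every vertex has out-degree exactly $d$ and positive in-degree, and no arc is contractible. Lemma 3.2 gives
$$N^-[v]\text{ contains a cycle for every }v\in V.\tag{5}$$
By Lemma 3.3, $|V|<k(d+1)^2\le d^3$. This bound justifies all union bounds over $V$ below. We will also use the identity
$$d^+_{V\setminus X}(v)=m-1+|M_X(v)|\qquad\text{whenever }|X|=2k-m.\tag{6}$$

Our first definition describes paths that can be paired into cycles without loss.

**Definition 4.1.** Let $m\ge1$. A family of $2k-m$ disjoint paths in $D$, with set of initial vertices $X$, is an **$m$-frame** if for some integer $\Delta\ge m$:

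- (i) every terminal vertex misses at most $\Delta$ vertices of $X$;
- (ii) every vertex of $X$ has at least $11\Delta$ in-neighbours among the terminal vertices.

**Lemma 4.1.** *If $c$ disjoint cycles together meet exactly $j\le m$ paths of an $m$-frame, then $2c-j<m$. In particular, there are no $m$ disjoint cycles that together meet at most $m$ paths of the frame.*

**Proof.** Discard the $j$ paths that meet the cycles. Define a graph $\Gamma$ on the remaining $N=2k-m-j$ paths by joining two of them if the terminal vertex of each sends an arc to the initial vertex of the other. Two adjacent paths form a cycle of $D$.

We have $N\ge10\Delta$ and $\delta(\Gamma)\ge10\Delta-\Delta-1\ge8\Delta$. Also, $\Gamma$ has at most $\Delta N$ non-edges. A vertex of degree less than $N/2$ lies in at least $N/3$ non-edges, so there are at most $6\Delta$ such vertices. By Lemma 3.6, $\Gamma$ is Hamiltonian, and hence has a matching of size $\lfloor N/2\rfloor$. Thus $D$ has $c+\lfloor N/2\rfloor$ disjoint cycles. If $2c-j\ge m$, this number is at least $k$. $\square$

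**Lemma 4.2.** *Let $h,\Delta$ be positive integers with $10h\le\Delta\le d$. Let $X\subseteq V$ satisfy $|X|=d\pm h$, and let $E$ be a set of at least $40\Delta$ vertices, each missing at most $h$ vertices of $X$. Then there is $X'\subseteq X$ with $|X'|=2k-4h$ and $|X\setminus X'|\le5h$ such that:*

- *(i) every vertex of $X'$ has at least $20\Delta$ in-neighbours in $E$;*
- *(ii) if a family of disjoint paths has $X$ as its set of initial vertices, and its terminal vertices include $E$ and each miss at most $\Delta$ vertices of $X$, then the paths starting in $X'$ form a $4h$-frame.*

**Proof.** At most $2h$ vertices of $X$ are missed by more than half of $E$. At least $d-3h\ge2k-4h$ vertices remain, and we choose $X'$ among them. This gives (i). Since $20\Delta-5h\ge19\Delta$, (ii) follows. $\square$

For disjoint sets $X,Y\subseteq V$, an **$(X,Y)$-cycle** is a cycle $C$ of $D[X\cup Y]$ with at most one vertex in $X$. Its **value** is $\operatorname{val}(C)=2-|C\cap X|$. We can now describe the extremal structure.

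**Definition 4.2.** Let $s\ge1$. An **$s$-core** is a triple $(X,Y,w)$, where $X,Y\subseteq V$ are disjoint and $w:Y\to[0,2]$, such that:

- (C1) $|X|=d\pm s$ and $w(Y)\le s$;
- (C2) $d^+_Y(v)\ge|M_X(v)|/2-s$ for every $v\in V$;
- (C3) with probability at least $1-1/d$, the set $R=Y(s^{-2/3})$ has the property that $w(C\cap R)\ge\operatorname{val}(C)$ for every $(X,R)$-cycle $C$.

An $s$-core is also an $s'$-core for every $s'\ge s$. The next lemma finds the paths of a frame inside a random set. The use of Menger's theorem in its second step is similar to an argument in [15].

**Lemma 4.3** (Linking lemma). *Let $(X,Y,w)$ be an $s$-core with $d^{0.01}\le s\le d$. Suppose $\Delta\ge100s$, $0<p\le1$ and $p\Delta\ge d^{0.005}$, and put $\alpha=\min\{1,p\Delta/(64s)\}$. Then whp $D[X\cup Y(p)]$ contains at least $\alpha|X|$ disjoint paths, each of which meets $X$ exactly in its initial vertex and ends at a vertex missing at most $\Delta$ vertices of $X$.*

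**Proof.** Call a vertex *rich* if it misses at most $\Delta$ vertices of $X$. Put $q=s^{-2/3}$, $t=\lceil p/q\rceil$ and $p'=p/t$. Then $p'\le q$, and either $p'=p$ or $p'\ge q/2$. Hence $p'\Delta\ge d^{0.003}$.

Split $Y(p)$ at random into $t$ parts, each distributed as $Y(p')$. Extend each part $R$ at random to a set $R^+$ distributed as $Y(q)$. By (C1)–(C3) and Chernoff's bound, the following hold with probability at least $1-2/d$:

- (A1) $w(C\cap R^+)\ge\operatorname{val}(C)$ for every $(X,R^+)$-cycle $C$;
- (A2) $w(R^+)\le2qs$ and $w(R)\le p'\Delta/50$;
- (A3) $d^+_{R^+}(v)>6qs$ whenever $|M_X(v)|>16s$, and $d^+_R(v)\ge0.4p'\Delta$ whenever $v$ is not rich.

As $t=o(d)$, whp these hold for all parts. Consider one part $R$. By (A1) and Lemma 3.1,
$$\delta^+(D[I])\le w(I)\quad\text{for every non-empty }I\subseteq R^+.\tag{7}$$

For $S\in\{R,R^+\}$ and $v\in X\cup S$, let $B_S(v,r)$ be the set of $y\in S$ that can be reached from $v$ by a path $P$ with $P-v\subseteq S$ and $w(P-v)\le r$. Its *boundary* consists of the other vertices of $S$ that have an in-neighbour in $B_S(v,r)\cup\{v\}$. A vertex $y$ lies in the boundary only for $r$ in an interval of length at most $w(y)$. So for some $r\in[0,1/2)$ the boundary has size at most $2w(S)$. We denote the corresponding ball by $B_S(v)$.

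First, we show that each $y\in R$ lies in $B_R(x)$ for at most $16s$ vertices $x\in X$. By (7), some $z\in B_{R^+}(y)$ has at most $3w(R^+)\le6qs$ out-neighbours in $R^+$. Thus $|M_X(z)|\le16s$ by (A3). If $y\in B_R(x)$, then $z\in B_{R^+}(x,r)$ for some $r<1$. By (A1), $zx$ is not an arc, so $x\in M_X(z)$, as required.

Second, let $x\in X$ be a vertex that is not rich. We show that $D[B_R(x)\cup\{x\}]$ contains at least $p'\Delta/4$ paths from $x$ to rich vertices that pairwise meet only in $x$. Otherwise, by Menger's theorem, some $T\subseteq B_R(x)$ with $|T|<p'\Delta/4$ meets all paths from $x$ to rich vertices in this digraph. Let $I$ be the set of vertices of $B_R(x)$ that can be reached from $x$ in this digraph while avoiding $T$. No vertex of $I\cup\{x\}$ is rich, so each has at least
$$0.4p'\Delta-|T|-2w(R)>w(R)$$
out-neighbours in $I$. Hence $I\ne\emptyset$, and this contradicts (7).

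Collect these paths over all $t$ parts. Every $x\in X$ that is not rich starts at least $p\Delta/4$ of them, and every vertex of $Y$ lies on at most $16s$ of them. For a rich $x\in X$, take the one-vertex path instead. Now distribute a mass $\alpha$ equally among the paths starting at each $x\in X$. A vertex of $X$ carries mass $\alpha\le1$, and a vertex of $Y$ carries mass at most $16s\cdot4\alpha/(p\Delta)\le1$. So every set meeting all these paths has size at least $\alpha|X|$. The lemma follows by applying Menger's theorem to their union. $\square$

We call $D$ **extremal** if it has a $d^{0.01}$-core. Lemma 4.4 excludes the extremal case, and Lemma 4.5 excludes the non-extremal case. Together they show that $D$ does not exist, which proves Theorem 1.1.

### 4.2 Extremal case

**Lemma 4.4.** *The digraph $D$ has no $d^{0.01}$-core.*

**Overview of Lemma 4.4.** We construct an $m$-frame with $m=O(d^{0.01})$ and find $m$ cycles that contradict Lemma 4.1. Most paths of the frame lie in a very sparse random set, and the others are cut off by a small separator. Thus almost every relevant vertex loses at most one out-neighbour to the non-initial vertices of the frame. Contracting arcs then produces $m-1$ of the required cycles. It fails to produce one more only if very many vertices miss exactly one initial vertex of the frame, and in that case (5) supplies the last cycle.

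**Proof of Lemma 4.4.** Suppose that $(X,Y,w)$ is an $s$-core with $s=d^{0.01}$. Put
$$h=\lceil100s\rceil,\qquad m=4h,\qquad\Delta=\lceil d^{0.9}\rceil,\qquad p=d^{-0.88}.$$

**Claim 4.1.** *At most $d^{2.51}$ vertices of $D$ miss at most $405h$ vertices of $X$.*

*Proof.* Put $h'=405h$, and let $A$ be the set of these vertices. By Lemma 4.3 with parameters $(1,h')$ in place of $(p,\Delta)$, there are $|X|$ disjoint paths from $X$ to $A$. Choose such paths with minimum total length. Then only their terminal vertices lie in $A$. Moreover, if $v\in A$ lies on none of the paths, then only the last two vertices of a path can be in-neighbours of $v$.

Let $A'$ be the set of $v\in A$ for which $N^-[v]$ avoids all the paths. Then $|A\setminus A'|\le(2d+1)|X|$. By Lemma 4.2, some of the paths form a $4h'$-frame. Hence (5) and Lemmas 3.3 and 4.1 give $|A'|^2<4h'd^3(d+1)^2$. Thus $|A|=O(d^{2.505})$. $\square$

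**Step 1. Choosing the frame.**

Independently put each vertex of $Y$ into $P_0$ with probability $1/2$, into $P_1$ with probability $p$, and otherwise into neither set. Apply Lemma 4.3 with parameters $(1/2,h)$ and with parameters $(p,\Delta)$. Whp we obtain:

- a family $\mathcal L_0$ of $40\Delta$ disjoint paths in $D[X\cup P_0]$ whose terminal vertices miss at most $h$ vertices of $X$;
- disjoint paths $U_x$, $x\in X$, in $D[X\cup P_1]$, where $U_x$ starts at $x$ and its terminal vertex misses at most $\Delta$ vertices of $X$.

Each of these paths meets $X$ exactly in its initial vertex. By shortening $U_x$, we may assume that all its non-terminal vertices miss more than $\Delta$ vertices of $X$.

Apply Lemma 4.2 to the terminal vertices of $\mathcal L_0$ to obtain $X'\subseteq X$ with $|X'|=2k-m$. We make the choices of $\mathcal L_0$ and $X'$ depend only on $P_0$. Let $\mathcal L$ consist of the paths of $\mathcal L_0$ that start in $X'$, and let $X^*$ and $E$ be its sets of initial and terminal vertices. Every vertex of $X'$ has at least $19\Delta$ in-neighbours in $E$.

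From now on, write $M(v)=M_{X'}(v)$. Call $v$ **low** if $|M(v)|\le100m$. For $x\in X'$, put
$$V_x=\{v\in V:M(v)=\{x\}\}.$$
Call $v$ **bad** if one of the following holds:

- $v$ is low and $d^+_{P_1}(v)\ge2$;
- $v\in V_x$ for some $x$ with $|V_x|\le\sqrt d$, and $d^+_{P_1}(v)\ge1$.

Since $|X\setminus X'|\le5h$, Claim 4.1 shows that there are at most $d^{2.51}$ low vertices. By (6), each has fewer than $101m$ out-neighbours outside $X'$. Given $P_0$, the vertices of $Y\setminus P_0$ lie in $P_1$ independently with probability $2p$. So the conditional expectation of the number of bad vertices is
$$O(d^{2.51}m^2p^2+d^{1.5}mp)=O(d^{0.77}).$$
By Markov's inequality, (6) and Chernoff's bound, we may fix $P_0$ and $P_1$ so that, in addition:

- (B1) there are at most $d^{0.8}$ bad vertices;
- (B2) every vertex that is not low has at least $70m$ out-neighbours outside $X'\cup P_1$.

Let $G$ be obtained from $D-P_1$ by deleting all arcs whose head is in $X'$. The paths of $\mathcal L$ lie in $G$. A path of $G$ can meet $X'$ only in its initial vertex, and $19\Delta-2m\ge11\Delta$. Therefore:

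- (B3) any family of at least $|E|-2m$ disjoint paths from $X^*$ to $E$ in $G$, together with the paths $U_x$ for those $x\in X'$ at which no path of the family starts, is an $m$-frame.

Let $S_0$ be the set of vertices in $X'\setminus X^*$ that are missed by no vertex of $E$. Then $|S_0|\ge|X'|-40\Delta(h+1)=d-o(d)$.

Suppose that $G$ has $m$ disjoint paths from $S_0$ to $E$. Applying Lemma 3.5 to these paths and $\mathcal L$, we obtain disjoint paths to $E$, of which $m$ start in $S_0$ and $|E|-m$ start in $X^*$. By (B3), the latter extend to an $m$-frame. By the definition of $S_0$, the former close into $m$ cycles, each meeting the frame in one vertex. This contradicts Lemma 4.1.

By Menger's theorem, there is a set $T_0$ with $|T_0|<m$ that meets all paths from $S_0$ to $E$ in $G$, and there are $|T_0|$ disjoint such paths, each containing exactly one vertex of $T_0$. Put $S=S_0\setminus T_0$ and $T=T_0\setminus X'$. Let $W$ be the set of vertices reachable from $S$ in $G-T_0$. Then $W\cap X'=S$ and $W\cap E=\emptyset$, and every arc of $G$ leaving $W$ ends in $T$.

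Consequently, the segments of these Menger paths from $T$ to $E$ avoid $W$. So do the paths of $\mathcal L$ that avoid $T$, and there are at least $|E|-m$ of those. Applying Lemma 3.5 in $G-W$, we obtain a family of disjoint paths to $E$ consisting of a path $Q_z$ from each $z\in T$ and at least $|E|-2m$ paths from $X^*$. By (B3), the latter extend to an $m$-frame
$$\mathcal F=\{F_x:x\in X'\},$$
where $F_x$ starts at $x$. We keep this frame for the rest of the proof. Note that $F_x=U_x$ for $x\in S$, that $W$ meets the frame exactly in $S$, and that the paths $Q_z$ avoid both $W$ and the frame.

**Step 2. Finding $m-1$ cycles.**

Define a subdigraph $J_0$ of $G$ on $W\cup T$ as follows. Each low vertex of $W$ keeps all its out-arcs in $G$. Each other vertex of $W$ keeps exactly $70m$ of them, which is possible by (B2). The vertices of $T$ keep none. All out-degrees in $J_0$ are less than $101m$.

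We now contract arcs. Every vertex $v$ carries a **bag**, which is initially $\{v\}$. When $uv$ is contracted, the bag of $u$ is added to that of $v$. A vertex is **full** if its bag contains more than $100m$ vertices of $S$. Starting from $J_0$, contract contractible arcs with no full end for as long as possible, and let $J$ be the resulting digraph.

The bags of $J$ partition $W\cup T$, and each contains at most $200m$ vertices of $S$. Each vertex of $J$ has the same out-degree as in $J_0$. By induction, every vertex in the bag of $v$ can reach $v$ by a path of $J_0$ inside that bag. Also, if $uv$ is an arc of $J$, then $J_0$ has an arc from $u$ to the bag of $v$. Hence disjoint paths and cycles of $J$ lift to disjoint paths and cycles of $J_0$.

A cycle of $J_0$ avoids $S\cup T$, and so avoids the frame. By Lemma 4.1,
$$J\text{ does not contain }m\text{ disjoint cycles.}\tag{8}$$

**Claim 4.2.** *If $t\le m$ and $J$ has at least $t$ full vertices, then $D$ has $t$ disjoint cycles, each of which meets the frame in exactly one vertex, and this vertex lies in $S$. Consequently, $J$ has at most $m-1$ full vertices.*

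*Proof.* Fix $t$ full vertices, and let $K$ be the set of vertices of $J$ that are low or lie in $T$. Suppose that fewer than $t$ vertices separate the chosen vertices from $K$ in $J$. Take a chosen vertex outside the separator. The vertices reachable from it while avoiding the separator lie outside $K$. They therefore induce a digraph with minimum out-degree at least $69m$. This contradicts (8) and Lemma 3.4.

Thus $J$ has $t$ disjoint paths from the chosen vertices to $K$. Lift them to $J_0$, and append $Q_z$ whenever a path ends at some $z\in T$. Each resulting path starts at a full vertex $v$ and ends at a vertex $y$ that misses at most $100m$ vertices of $S$. So the bag of $v$ contains a vertex $x\in S$ such that $yx$ is an arc of $D$. This arc and a path from $x$ to $v$ inside the bag complete a cycle. These $t$ cycles have the required properties. The last assertion follows from Lemma 4.1. $\square$

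Let $B$ be the set of vertices of $J$ that are not full and have positive in-degree in $J$.

**Claim 4.3.** $|B|=O(m^3)$.

*Proof.* Let $B'$ consist of the vertices of $B$ with no full in-neighbour. By Claim 4.2, $|B\setminus B'|\le101m^2$. No arc of $J$ entering a vertex $v\in B'$ is contractible. By Lemma 3.2, $N^-_J[v]$ is contained in $B$ and contains a cycle. Now (8) and Lemma 3.3, applied to $J[B]$, give $|B'|^2\le m|B|(101m)^2$. The claim follows. $\square$

**Claim 4.4.** *The digraph $J$ has exactly $m-1$ full vertices, and $|V_x|>\sqrt d$ for at least $d/2$ vertices $x\in S$.*

*Proof.* For $x\in S$, let $v_x$ be the vertex of $J$ whose bag contains $x$. Discard $x$ if $v_x$ is full, is bad, or lies in $B\cup T$. By (B1) and Claims 4.2 and 4.3, this discards at most $200m(2m+d^{0.8}+O(m^3))=o(d)$ vertices.

Also discard $x$ if $v_xx$ is an arc of $D$. In that case the bag of $v_x$ contains a cycle that meets the frame only in $x$. By Lemma 4.1, there are fewer than $m$ such bags, so we discard only $O(m^2)$ further vertices. At least $d/2$ vertices of $S$ remain.

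Let $x$ be one of them and put $v=v_x$. Then $v\in W$, and $v$ has no in-neighbour in $J$. So every arc of $J$ leaving $v$ is contractible. Since $v$ is not full, all its out-neighbours in $J$ must be full. Thus its out-degree in $J$ is at most $m-1$, and in particular $v$ is low. By (6), this out-degree equals
$$m-1+|M(v)|-d^+_{P_1}(v).$$
Here $x\in M(v)$, and $d^+_{P_1}(v)\le1$ because $v$ is not bad. It follows that $M(v)=\{x\}$, that $d^+_{P_1}(v)=1$, and that there are exactly $m-1$ full vertices. Finally, $v\in V_x$ has an out-neighbour in $P_1$ but is not bad, so $|V_x|>\sqrt d$. $\square$

**Step 3. Finding the last cycle.**

By Claims 4.2 and 4.4, there are vertices $x_1,\dots,x_{m-1}\in S$ and disjoint cycles $C_1,\dots,C_{m-1}$ such that $C_i$ contains $x_i$ and avoids
$$F=\bigcup\{F_x:x\in X'\setminus\{x_1,\dots,x_{m-1}\}\}.$$
Keeping the vertices $x_i$ fixed, choose such cycles with minimum total length. By Lemma 4.1,
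$$\text{every cycle disjoint from }C_1,\dots,C_{m-1}\text{ meets at least two of the paths forming }F.\tag{9}$$

Let $V^*$ be the union of the disjoint sets $V_x$ over $x\in S\setminus\{x_1,\dots,x_{m-1}\}$. By Claim 4.4, $|V^*|\ge d^{1.5}/3$. Every vertex of $V^*$ sends an arc to every $x_i$.

List the vertices of $C_i$ in order, starting at $x_i$. By minimality, only the last of them can lie in $V^*$. Similarly, if $v\in V^*$ lies outside $F\cup C_1\cup\dots\cup C_{m-1}$, then only the last two vertices of $C_i$ can be in-neighbours of $v$.

Choose $v\in V^*$ that lies on no $C_i$, is not an out-neighbour of either of the last two vertices of any $C_i$, and is not the terminal vertex of any $U_x$. This is possible because these conditions exclude only $O(md)$ vertices. Let $M(v)=\{x\}$. Then $v$ misses at most $5h+1\le\Delta$ vertices of $X$, so $v$ does not lie on $F_x=U_x$.

Let $x'\in X'\setminus\{x,x_1,\dots,x_{m-1}\}$. Then $vx'$ is an arc. If $v$ were on $F_{x'}$, this arc would close a cycle inside $F_{x'}$, contrary to (9). Hence $v\notin F$, and so $v$ has no in-neighbour on any $C_i$. Nor does $v$ have an in-neighbour on $F_{x'}$, since this would give a cycle inside $F_{x'}\cup\{v\}$, again contrary to (9).

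Therefore $N^-[v]$ avoids all the cycles $C_i$, and $N^-[v]\cap F\subseteq F_x$. By (5), $N^-[v]$ contains a cycle. This contradicts (9) and completes the proof. $\square$

### 4.3 Non-extremal case

**Lemma 4.5.** *The digraph $D$ has a $d^{0.01}$-core.*

**Proof.** The following claim is used both to find a first core and to improve it. Its proof removes random cycles one at a time. In a short first stage, the process asks for slightly more value per unit of out-degree than a complete digraph would give. If that stage succeeded, the surplus would cover all later errors and we would find too many cycles. So the process stops in the first stage, and the obstruction is a core.

**Claim 4.5.** *Fix $0<\eta<1$, put $\gamma=\eta/1000$, and let $d$ be large. Let $m\ge d^{0.01}$ be an integer, and let $X,Y\subseteq V$ be disjoint with $|X|=2k-m$. Suppose that*
$$d^+_Y(v)\ge(1-\gamma^3)(m+|M_X(v)|)\quad\text{for all }v\in V,\tag{10}$$
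*and that every family of disjoint $(X,Y)$-cycles has total value less than $m$. Then $D$ has an $\eta m$-core.*

*Proof.* Put $q=(\eta m)^{-2/3}$ and $A_v=N^+(v)\cap Y$. Call a vertex set $S$ **thin** if $|S\cap A_v|\le2q|A_v|$ for all $v\in V$. Since $q|A_v|=\Omega(m^{1/3})$, Chernoff's bound gives the following for each fixed $Y'\subseteq Y$:
$$\text{with probability at least }1-1/d,\text{ the set }Y'(q)\cup\{z\}\text{ is thin for every }z\in V.\tag{11}$$

Put $\tau_0=1$, and define recursively
$$\nu_i=\begin{cases}(1+\gamma)\tau_im,&\text{if }\tau_i\ge1-\gamma,\\(1-2\gamma^3)\tau_im,&\text{otherwise,}\end{cases}\qquad\tau_{i+1}=\tau_i\Big(1-\frac1{\nu_i}\Big).$$
Thus $\tau_i$ first decreases in steps of $1/((1+\gamma)m)$, and then in steps of $1/((1-2\gamma^3)m)$. Let $\ell$ be the first index with $\tau_\ell<\gamma^3$. Then $\tau_\ell\ge\gamma^3/2$, and
$$2m\ge\ell\ge\big(\gamma(1+\gamma)+(1-\gamma-\gamma^3)(1-2\gamma^3)\big)m-O(1)\ge(1+\gamma^2/2)m.\tag{12}$$

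Start with $X_0=X$ and $Y_0=Y$. At time $i<\ell$, consider the linear program which assigns numbers $g(C)\ge0$ to the thin $(X_i,Y_i)$-cycles and maximizes $\sum_C\operatorname{val}(C)g(C)$ subject to
$$\sum_{C\ni y}g(C)\le1\quad\text{for all }y\in Y_i.$$
If the optimum is less than $\nu_i$, stop. Otherwise, scale an optimal solution so that its objective value is exactly $\nu_i$. Then $\sum_Cg(C)\le\nu_i$. Select the cycle $C$ with probability $g(C)/\nu_i$, and select nothing with the remaining probability. Delete the selected vertices from $X_i$ and $Y_i$ to obtain $X_{i+1}$ and $Y_{i+1}$.

We freeze all random variables when the process stops. The expected value selected at each step is $1$. So the total selected value minus the number of steps is a martingale with increments at most $1$ in absolute value. Each $y\in Y_i$ is deleted with probability at most $1/\nu_i$. So for each $v\in V$, the sequence
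$$\frac{|A_v\cap Y_i|}{\tau_i|A_v|}$$
is a submartingale starting at $1$. Its increments are $O(q)$, since the selected cycles are thin. By Azuma's inequality, it ends below $1-m^{-0.1}$ with probability at most $\exp(-\Omega(m^{2/15}))$.

Hence there is an outcome, with final time $i\le\ell$, in which the total selected value is at least $i-o(m)$ and
$$d^+_{Y_i}(v)\ge(1-o(1))\tau_i|A_v|\quad\text{for all }v\in V.\tag{13}$$
The total value is less than $m$, so (12) gives $i<\ell$. By linear programming duality, there is $w:Y_i\to[0,\infty)$ such that $w(Y_i)<\nu_i$ and
$$w(C\cap Y_i)\ge\operatorname{val}(C)\quad\text{for every thin }(X_i,Y_i)\text{-cycle }C.\tag{14}$$
We may assume that $w\le2$.

Put $\varphi(y)=w(y)-\|w(y)\|/40$. By (10), (11), (13) and Chernoff's bound, some outcome $R$ of $Y_i(q)$ is thin and non-empty and satisfies
$$\delta^+(D[R])\ge(1-\gamma^3-o(1))q\tau_im,\qquad\varphi(R)\le q\varphi(Y_i)+o(qm).$$
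By (14), every cycle of $D[R]$ has weight at least $2$. Lemma 3.1 therefore gives
$$(1-\gamma^3-o(1))\tau_im\le w(Y_i)-\frac1{40}\sum_{y\in Y_i}\|w(y)\|.$$
Since $w(Y_i)<\nu_i$, the process must have stopped with $\tau_i\ge1-\gamma$. It follows that
$$|X\setminus X_i|\le i\le2\gamma m,\qquad w(Y_i)=m\pm2\gamma m,\qquad\sum_{y\in Y_i}\|w(y)\|\le41\gamma m.$$

Define
$$Z=\{y\in Y_i:1/2\le w(y)\le3/2\},\qquad X'=X_i\cup Z,\qquad Y'=Y_i\setminus Z,$$
and let $w'=\min\{2,2w\}$ on $Y'$. We check that $(X',Y',w')$ is an $\eta m$-core.

For $y\in Y'$ we have $w(y)\le3\|w(y)\|$, so $w(Y')\le123\gamma m$. For $y\in Z$ we have $|w(y)-1|=\|w(y)\|$, so $|Z|=m\pm166\gamma m$. Hence $|X'|=2k\pm168\gamma m$ and $w'(Y')\le246\gamma m$. This proves (C1).

By (10) and (13), every $v\in V$ satisfies
$$d^+_{Y'}(v)\ge(1-2\gamma)(m+|M_X(v)|)-|Z|+|M_Z(v)|\ge\frac{|M_{X'}(v)|}2-168\gamma m.$$
This proves (C2).

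Finally, suppose that $R'=Y'(q)$ satisfies the conclusion of (11), and let $C$ be an $(X',R')$-cycle. Then $C$ is thin. If $C$ avoids $Z$, then (14) gives the inequality required in (C3). If $C$ contains some $z\in Z$, then $C$ avoids $X_i$, so (14) gives $w(C\cap R')\ge2-w(z)\ge1/2$. Thus $w'(C\cap R')\ge1$, which is the value of $C$ as an $(X',R')$-cycle. This proves (C3). $\square$

Now put $\gamma=10^{-6}$, $p=\gamma^3/3$ and $\varepsilon=p^2/10^5$. Claim 4.5 applies with $X=\emptyset$, $Y=V$, $m=2k$ and $\eta=\varepsilon/2$, because $D$ does not contain $k$ disjoint cycles. So $D$ has an $\varepsilon d$-core. It remains to show that if $D$ has an $s$-core $(X,Y,w)$ with $d^{0.01}\le s\le\varepsilon d$, then it has an $(s/2)$-core.

Put $h=\lceil100s\rceil$, $m=4h$ and $\Delta=\lfloor pd/50\rfloor$. Then $10h\le\Delta$, $p\Delta\ge64s$ and $p|X|\ge40\Delta$. Let $P=Y(p)$, and apply Lemma 4.3 with parameters $(p,h)$ and $(p,\Delta)$. Whp $D[X\cup P]$ contains both:

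- $40\Delta$ disjoint paths from $X$ to vertices missing at most $h$ vertices of $X$;
- $|X|$ disjoint paths from $X$ to vertices missing at most $\Delta$ vertices of $X$.

By Chernoff's bound, whp we also have $d^+_P(v)\le2p\,d^+_Y(v)+\sqrt s$ for all $v\in V$. Fix a set $P$ with these properties.

Combine the two families by Lemma 3.5, and apply Lemma 4.2 with $E$ the set of terminal vertices of the first family. This gives an $m$-frame whose set of initial vertices is some $X'\subseteq X$, and whose other vertices lie in $P$. Put $Y'=V\setminus(X'\cup P)$. Since $Y\subseteq V\setminus X'$, (6) gives
$$d^+_{Y'}(v)\ge(1-2p)(m-1+|M_{X'}(v)|)-\sqrt s\ge(1-\gamma^3)(m+|M_{X'}(v)|)$$
for all $v\in V$.

Suppose that some family of disjoint $(X',Y')$-cycles has total value at least $m$. A minimal such family has $c\le m$ cycles, and they contain $j\le c$ vertices of $X'$. These cycles meet exactly $j$ paths of the frame, and their total value is $2c-j\ge m$. This contradicts Lemma 4.1.

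Thus Claim 4.5 applies to $X'$ and $Y'$ with $\eta=1/1000$. As $m/1000\le s/2$, it gives an $(s/2)$-core. The lower bound on $d$ needed in this step does not depend on $s$, so we can repeat the step until $s\le d^{0.01}$. This proves Lemma 4.5, and with it Theorem 1.1. $\square$
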